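\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\cdim}{conf.dim}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tri}{Tri}
\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

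\title[Rigidity for actions on $\CAT(-1)$ spaces]{Rigidity for convex-cocompact actions on $\CAT(-1)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C24, 53C35; Secondary: 20F67, 30L10, 53C23}
\keywords{convex-cocompact action, conformal dimension, $\CAT(-1)$ space, Ptolemy space}

\begin{abstract}
Let a non-elementary hyperbolic group $\Gamma$ act convex-cocompactly on an arbitrary $\CAT(-1)$ space $X$. We prove that the Hausdorff dimension of the limit set equals the Ahlfors regular conformal dimension of $\partial\Gamma$ if and only if $\Gamma$ acts cocompactly on an isometric copy of a rank-one symmetric space inside $X$. Earlier theorems of Bourdon, Bonk--Kleiner, and David--Kinneberg assumed either that $\Gamma$ is a lattice or that $X$ is symmetric.

The proof takes place on the limit set. We identify the Green function of a Laplacian there, and use it to derive a second order differential equation for the distance along M\"obius circles. This equation forces the M\"obius group to be doubly transitive.
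\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Bowen \cite{Bowen} discovered that a quasi-Fuchsian group whose limit set has Hausdorff dimension $1$ must be Fuchsian. His theorem was the first of many in which a negatively curved object of least possible dimension, or entropy, turns out to be symmetric. Another is the entropy rigidity theorem of Hamenst\"adt \cite{Ha90}.

A common setting for these results is that of a \emph{convex-cocompact} action $\Gamma\acts X$ on a $\CAT(-1)$ space: an isometric, properly discontinuous action that is cocompact on some invariant convex set. We measure the limit set $\Lambda(\Gamma)\subset\partial X$ with a visual metric $e^{-(x,y)_p}$, where $p\in X$. Rank-one symmetric spaces will always be non-compact and scaled to have maximal sectional curvature $-1$. Bourdon treated the case in which the \emph{group} comes from a symmetric space, with the hyperbolic plane supplied by Bonk and Kleiner.

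\begin{theorem}[\cite{Bou96}, \cite{BKqf}]\label{latticethm}
Suppose that a uniform lattice $\Gamma$ of a rank-one symmetric space $S$ acts convex-cocompactly on a $\CAT(-1)$ space $X$. Then $\Hdim(\Lambda(\Gamma))\ge\Hdim(\partial S)$, with equality exactly when $\Gamma$ acts cocompactly on an isometric copy of $S$ in $X$.
\end{theorem}

For a general hyperbolic group, the role of $\Hdim(\partial S)$ is played by the Ahlfors regular conformal dimension $\cdim_{\AR}(\partial\Gamma)$. This is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to $\partial\Gamma$. Rigidity is then known when the \emph{space} is symmetric, by work of Bonk and Kleiner in the real hyperbolic case and of David and Kinneberg in general.

\begin{theorem}[\cite{BKconf}, \cite{DK}]\label{DKthm}
Suppose that a non-elementary hyperbolic group $\Gamma$ acts convex-cocompactly on a rank-one symmetric space $X$. Then $\Hdim(\Lambda(\Gamma))\ge\cdim_{\AR}(\partial\Gamma)$, with equality exactly when $\Gamma$ acts cocompactly on an isometric copy of some rank-one symmetric space in $X$.
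\end{theorem}

Our purpose is to show that no symmetry needs to be assumed of either the group or the space.

\begin{theorem}\label{mainthm}
Suppose that a non-elementary hyperbolic group $\Gamma$ acts convex-cocompactly on a $\CAT(-1)$ space $X$. Then
$$\Hdim(\Lambda(\Gamma))\ge\cdim_{\AR}(\partial\Gamma),$$
with equality if and only if $X$ contains a $\Gamma$-invariant isometric copy of a rank-one symmetric space on which $\Gamma$ acts cocompactly.
\end{theorem}

The inequality is standard, and the content is the case of equality. We deduce it from a statement that involves only the boundary. Recall that a map is \emph{M\"obius} if it preserves metric cross-ratios.

\begin{theorem}\label{mobthm}
Let $Z$ be a compact Ahlfors $Q$-regular metric space with $Q=\cdim_{\AR}(Z)>1$. Suppose that a group $\Gamma$ acts on $Z$ by M\"obius homeomorphisms, and that the action on the space $\Tri(Z)$ of distinct triples is properly discontinuous and cocompact. Then $Z$ is M\"obius equivalent to the boundary of a rank-one symmetric space.
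\end{theorem}

\begin{remark}
The word ``M\"obius'' in the hypothesis cannot be weakened to ``uniformly quasi-M\"obius'', even if one asks only that $Z$ be a topological sphere. The boundaries of Bourdon's right-angled Fuchsian buildings are Menger curves that attain their conformal dimension \cite{Bou97,BP}, and uniform lattices act on them in this weaker sense.
\end{remark}

By a theorem of Connell \cite{Con}, which rests on Hamenst\"adt's hyperbolic rank rigidity \cite{Ha91}, a closed Riemannian manifold of dimension at least $3$ and curvature at most $-1$ is locally symmetric if its visual boundary carries a path family of positive modulus. Under the same modulus hypothesis, David and Kinneberg found many hyperbolic planes in a $\CAT(-1)$ space \cite[Proposition 3.6]{DK}, and they asked what global geometry can occur. Theorem \ref{mainthm} answers this question.

\begin{corollary}\label{modcor}
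Let $\Gamma\acts X$ be a convex-cocompact action on a $\CAT(-1)$ space with $\Hdim(\Lambda(\Gamma))>1$. Assume that $\Lambda(\Gamma)$, with its Hausdorff measure, carries a family of non-constant paths of positive $p$-modulus for some $p\ge1$, or supports a Poincar\'e inequality, or is a Lipschitz differentiability space. Then $\Gamma$ acts cocompactly on an isometric copy of a rank-one symmetric space in $X$.
\end{corollary}

Our argument starts where that of \cite{DK} does. The space $Z$ supports a Poincar\'e inequality \cite{BKconf}, its tangents are copies of $Z$ with a point sent to infinity \cite{BKqf}, and blown-up charts are submetries \cite{CKS}. In \cite{DK}, the group law on a tangent is inherited from an ambient Carnot group, where horizontal lifts of curves are unique. Here there is no ambient group and no smooth structure, and lifts might a priori branch.

We therefore study the distance function itself. We first show that it satisfies the Laplace equation familiar from groups of Heisenberg type \cite{Kap}. This makes it continuously differentiable, and then gives a formula for its second derivative along lines in terms of a constant algebraic curvature tensor. Because $Z$ has finite dimension, the sectional curvatures of this tensor are at most $3$, which is their value in the Heisenberg group. That bound is what is needed to prove, by a maximum principle, that a certain invariant of triples is symmetric. The symmetry produces translations, and a theorem of Freeman and Le Donne \cite{FL} then recognizes $Z$.

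Section \ref{prelims} collects the background. Section \ref{green} develops the potential theory, and Sections \ref{first} and \ref{second} treat first and second derivatives of the distance. The curvature bound is in Section \ref{curv} and the translations are built in Section \ref{homog}. The results stated above are proved in Section \ref{mainproof}.

\section{Preliminaries}\label{prelims}

Until Section \ref{mainproof}, we fix $Z$, $Q$ and $\Gamma$ as in Theorem \ref{mobthm}. The metric of $Z$ is denoted by $\rho$ and its Hausdorff $Q$-measure by $\mu_0$. By Bowditch \cite{Bowd}, $\Gamma$ is a non-elementary hyperbolic group with boundary $Z$, so every orbit in $Z$ is dense. By \cite[Theorem 1.3]{BKconf}, $Z$ is $Q$-Loewner. Hence it is quasiconvex and supports a $(1,Q)$-Poincar\'e inequality \cite{HK}.

\subsection{Parabolic metrics}
For $\om\in Z$, set
$$Z_\om=Z\setminus\{\om\},\qquad d_\om(x,y)=\frac{\rho(x,y)}{\rho(x,\om)\rho(y,\om)}.$$
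A \emph{parabolic space} is a pair $(Z_\om,d)$, where $d$ is a positive multiple of $d_\om$. We write $\mu$ for its Hausdorff $Q$-measure and $r_y=d(\cdot,y)$. For $d=d_\om$ the measure is $\mu_\om=\rho(\cdot,\om)^{-2Q}\mu_0$. The \emph{inversion} of $d$ at $x\in Z_\om$ is
$$d^x(y,z)=\frac{d(y,z)}{d(x,y)d(x,z)},\qquad d^x(y,\om)=\frac1{d(x,y)},$$
and $(Z_x,d^x)$ is again a parabolic space.

Each $g\in\Gamma$ satisfies $\rho(gx,gy)^2=|g'(x)||g'(y)|\rho(x,y)^2$ for a continuous function $|g'|>0$. So $g\colon (Z_\om,d_\om)\to (Z_{g\om},d_{g\om})$ multiplies distances by $|g'(\om)|^{-1}$. Let $\Gamma$ act on
$$\cG=\{(\om,x,R):\ \om\in Z,\ x\in Z_\om,\ R>0\}$$
by $g(\om,x,R)=(g\om,gx,R/|g'(\om)|)$. The map $(\om,x,y)\mapsto(\om,x,d_\om(x,y))$ from $\Tri(Z)$ to $\cG$ is equivariant and proper, and it is onto because $Z$ is connected. Thus $\Gamma\acts\cG$ is properly discontinuous and cocompact. This action commutes with the scalings $R\mapsto\lambda R$, and both preserve the measure
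$$d\nu=\rho(\om,x)^{-2Q}\,d\mu_0(\om)\,d\mu_0(x)\,dR/R.$$

For limit sets in $\CAT(-1)$ spaces, the first two parts of the next lemma go back to \cite{BKqf} and \cite{FS}.

\begin{lemma}\label{parabolic}
\begin{enumerate}[(i)]
\item Each $d_\om$ is a metric.
\item Let $(Z_{\om_n},d_n,x_n)$ be pointed parabolic spaces. After applying elements of $\Gamma$ and passing to a subsequence, we have $\om_n\to\om$, $x_n\to x\ne\om$, and $d_n=\lambda_nd_{\om_n}$ with $\lambda_n\to\lambda\in(0,\infty)$.
\item Parabolic spaces are proper, Ahlfors $Q$-regular and quasiconvex, and they support a $(1,Q)$-Poincar\'e inequality, all with uniform constants.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) restates cocompactness on $\cG$. For (i), fix $x\ne\om$ and choose $g_n$ so that $g_n(x,\om,1/n)$ subconverges in $\cG$, say to $(x',\om',R')$. Along this subsequence $g_nz\to x'$ for each $z\ne\om$. In the identity
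$$d_\om(y,z)=\frac{|g_n'(\om)|\,\rho(g_ny,g_nz)}{\rho(g_ny,g_n\om)\rho(g_nz,g_n\om)},$$
the denominator tends to $\rho(x',\om')^2$. So $d_\om$ is a limit of metrics.

Since the action on $\cG$ commutes with scaling, every ball in a parabolic space is similar to an arbitrarily small ball $B(x',R')\subset (Z_{\om'},d_{\om'})$, with a uniform lower bound on $\rho(x',\om')$. Near such a ball, $d_{\om'}$ and $\rho$ are uniformly comparable. This gives (iii).
\end{proof}

In particular, $Z$ has no cut points, and every tangent of a parabolic space is a parabolic space, carrying a multiple of its Hausdorff measure. Part (i) is equivalent to the Ptolemy inequality
\begin{equation}\label{ptolemy}
|d(x,y)d(x',y')-d(x,y')d(x',y)|\le d(x,x')d(y,y'),
\end{equation}
which holds both for $\rho$ and for the parabolic metrics. If $\Lip f$ denotes the pointwise upper Lipschitz constant of $f$, it follows that
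\begin{equation}\label{loglip}
\Lip(\log r_y-\log r_{y'})\le\frac{d(y,y')}{r_y\,r_{y'}}.
\end{equation}

\subsection{Differentiation}
A map $\phi$ is a \emph{submetry} if $\phi(B(x,R))=B(\phi(x),R)$ for all $x$ and $R$. We use the following facts about a complete doubling space with a $(1,Q)$-Poincar\'e inequality.
\begin{enumerate}
\item[(D1)] The space is covered by countably many charts $(U,\psi)$ of bounded dimension, in which every locally Lipschitz function $f$ has a differential $Df$ almost everywhere. The cotangent spaces carry norms with $\|Df\|=\Lip f$, and this is the minimal weak upper gradient of $f$ \cite[Sections 4 and 6]{Ch}.
\item[(D2)] If $f_n\to f$ with locally bounded Lipschitz constants, then $Df_n\to Df$ weak-$*$ in $L^\infty_{\rm loc}$. This is the closability of $D$ \cite[Section 4]{Ch}.
\item[(D3)] If $f$ is locally Lipschitz and $\|Df\|\le L$ almost everywhere near $x$, then $f$ is $CL$-Lipschitz near $x$. This follows from the Poincar\'e inequality by telescoping.
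\item[(D4)] At almost every point of a $k$-dimensional chart, every blow-up $\hat\psi$ of $\psi$ is a submetry onto $\R^k$ with some norm \cite[Theorem 1.12]{CKS}.
\item[(D5)] At almost every point, every blow-up of a given Lipschitz function minimizes $\int\|Df\|^Q$ among its compactly supported perturbations \cite[Theorem 10.2]{Ch}.
\end{enumerate}

Give each cotangent space the inner product $\langle\cdot,\cdot\rangle$ whose unit ball is the John ellipsoid of the norm. The associated length $|\cdot|$ is uniformly comparable to $\|\cdot\|$. For $f$ locally Lipschitz and $h\in L^\infty_{\rm loc}$ on an open subset of a parabolic space, we write $\Delta f=h$ if
$$\int\langle Df,D\chi\rangle\,d\mu=-\int h\chi\,d\mu$$
for all compactly supported Lipschitz $\chi$. We call $f$ \emph{harmonic} if $\Delta f=0$. The inner products for $d_\om$ and $\rho$ are related by
\begin{equation}\label{conformal}
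\langle\cdot,\cdot\rangle_\om\,d\mu_\om=\rho(\cdot,\om)^{4-2Q}\langle\cdot,\cdot\rangle_0\,d\mu_0 .
\end{equation}
By (D2), the equation $\Delta f=h$ therefore passes to locally uniform limits with locally bounded Lipschitz constants, even when the space varies as in Lemma \ref{parabolic}(ii). We stress that no $(1,2)$-Poincar\'e inequality is available, so the usual elliptic theory cannot be quoted.

\subsection{Lines}
A \emph{line} is an isometric embedding $\ell\colon\R\to Z_\om$. By \eqref{ptolemy}, each $r_y$ is convex along each line (cf.\ \cite{FLS}). Hence so are the Busemann functions
$$b^\pm_\ell(y)=\lim_{t\to\infty}\big(d(y,\ell(\pm t))-t\big).$$

Let $\phi\colon Z_\om\to V$ be a submetry onto a finite-dimensional normed space. Every $L$-Lipschitz curve in $V$ has an $L$-Lipschitz lift starting at any point over its initial point; see \cite[Lemma 4.4]{BJLPS} or \cite[Lemma 4.3]{DK}. For a unit vector $v$, a \emph{$v$-line} is a $1$-Lipschitz curve with $\phi(\ell(t))=\phi(\ell(0))+tv$ for all $t\in\R$. Such a curve is a line, and there is one through each point. If two $v$-lines pass through the same point, then the past of one and the future of the other form a $v$-line. If $\phi(\ell(0))=0$ and $\xi\in V^*$ satisfies $\|\xi\|=\xi(v)=1$, then
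\begin{equation}\label{buslower}
b^+_\ell\ge-\xi\circ\phi,\qquad b^-_\ell\ge\xi\circ\phi,
\end{equation}
with equality on $\ell$.

We call $f$ \emph{differentiable at $x$ with respect to $\phi$} if $f(y)-f(x)=\xi(\phi(y)-\phi(x))+o(d(x,y))$ for some $\xi\in V^*$. Testing on $v$-lines shows that $\xi$ is unique, that $\|\xi\|=\Lip f(x)$, and that $\xi=0$ at a local extremum.

\section{Harmonic functions on parabolic spaces}\label{green}

The aim of this section is to compute the Laplacian of the distance function, and to extract from the answer the elliptic estimates that we need. Let $k$ be the largest dimension of a chart of positive measure in $Z$.

\begin{lemma}\label{charts}
There is a $k$-dimensional normed space $V$ such that every parabolic space admits a submetry $\phi$ onto $V$ with harmonic components. Every locally Lipschitz function is differentiable almost everywhere with respect to any such $\phi$.
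\end{lemma}

We call such a map a \emph{linear chart}, and use it to regard differentials as elements of $V^*$.

\begin{proof}
For any submetry $\phi$ onto a $k$-dimensional space $V$, we have $\Lip(\xi\circ\phi)\equiv\|\xi\|$. So at almost every point, $\xi\mapsto D(\xi\circ\phi)$ embeds $V^*$ isometrically in the cotangent space. It is onto by the choice of $k$. This proves the last assertion, and it shows that $\langle\cdot,\cdot\rangle$ corresponds to a fixed inner product on $V^*$.

Now blow up a $k$-dimensional chart of a parabolic space at a point where (D4) holds, and where (D5) holds for all rational combinations of the coordinates. We obtain a submetry $\phi$ from a parabolic space onto some $V$, such that
$$\int\big(\|\xi+tDf\|^Q-\|\xi\|^Q\big)\,d\mu\ge0$$
for all $t\in\R$ and all compactly supported Lipschitz $f$. This holds for rational $\xi$, hence for all $\xi$. If the dual norm is differentiable at $\xi$, with derivative $v\in V$, we get $\int Df(v)\,d\mu=0$. Such $\xi$ are dense and satisfy $\xi(v)=\|\xi\|$, so these $v$ span $V$. Thus $\int Df\,d\mu=0$, which says that the components of $\phi$ are harmonic.

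Applying $\Gamma$ gives linear charts for a dense set of $\om$. Rescaling and taking limits gives them on every parabolic space.
\end{proof}

Put $u_y=\log\rho(\cdot,y)$.

\begin{lemma}\label{poles}
Almost every $\om\in Z$ has the following property. If $\om_n\to\om$ with $\om_n\neq\om$, then the functions $h_n=(u_{\om_n}-u_\om)/\rho(\om_n,\om)$ subconverge, with locally bounded Lipschitz constants, to a harmonic function on $Z_\om$.
\end{lemma}

\begin{proof}
The Lipschitz bounds follow from \eqref{ptolemy}. At almost every $\om$, the function $u_y$ is differentiable for all $y$ in a countable dense set, and hence for all $y\ne\om$ by \eqref{loglip}. Let $L$ be the span of the constants and the components of $y\mapsto Du_y(\om)$. This is a space of locally Lipschitz functions on $Z_\om$, of dimension at most $k+1$. Since $h_n(y)$ is a difference quotient of $u_y$ at $\om$, every subsequential limit of $h_n$ lies in $L$. Moreover,
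$$d_\om(y,\om_n)=\frac{\exp\big(\rho(\om_n,\om)h_n(y)\big)}{\rho(\om_n,\om)}=\frac1{\rho(\om_n,\om)}+h_n(y)+o(1),$$
so $L$ contains every Busemann function of $Z_\om$.

Take a linear chart $\phi$ and a point $y$ at which all members of $L$ are differentiable, and normalize so that $\phi(y)=0$. Given a unit $\xi\in V^*$, choose a unit $v$ with $\xi(v)=1$ and a $v$-line $\ell$ with $\ell(0)=y$. By \eqref{buslower}, $Db_\ell^\pm(y)=\mp\xi$. Thus $f\mapsto Df(y)$ maps $L$ onto $V^*$, and its kernel consists of the constants. It follows that $b^+_\ell+b^-_\ell=0$, and then $b^+_\ell=-\xi\circ\phi$ by \eqref{buslower}. So $L$ is the space of affine functions of $\phi$, and these are harmonic.
\end{proof}

\begin{prop}\label{laplace}
In every parabolic space, and for every point $y$ in it,
$$\Delta r_y=(Q-1)\frac{|Dr_y|^2}{r_y}\qquad\text{away from }y.$$
\end{prop}

\begin{proof}
Let $f$ be Lipschitz on $Z$. For $y$ outside its support, set
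$$J(y)=\int\big(\langle Du_y,Df\rangle_0+(Q-2)f|Du_y|_0^2\big)\,d\mu_0 .$$
This is locally Lipschitz by \eqref{loglip}. Suppose that $y$ has the property in Lemma \ref{poles}. By (D2), every limit of difference quotients of $J$ at $y$ has the form
$$\int\big(\langle Dh,Df\rangle_0+(2Q-4)f\langle Dh,Du_y\rangle_0\big)\,d\mu_0=\int\big\langle Dh,D(fe^{(2Q-4)u_y})\big\rangle_y\,d\mu_y$$
with $h$ harmonic on $Z_y$, and so it vanishes. By (D3), $J$ is locally constant.

Now let $\om,x,y$ be arbitrary distinct points. There is a path from $y$ to $\om$ that avoids $x$. Hence $J(y)=J(\om)$ whenever $f$ is supported close enough to $x$. Put $w=u_y-u_\om$ and $\chi=fe^{(2Q-4)u_\om}$. By \eqref{conformal},
$$0=J(y)-J(\om)=\int\big(\langle Dw,D\chi\rangle_\om+(Q-2)\chi|Dw|_\om^2\big)\,d\mu_\om .$$
Thus $\Delta w=(Q-2)|Dw|^2$ near $x$ in $Z_\om$. As $r_y$ is a constant multiple of $e^w$, the proposition follows.
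\end{proof}

Fix $\Psi$ with $\Psi'(r)=r^{1-Q}$, and let $G_y=\Psi(r_y)$. By the proposition, $G_y$ is harmonic away from $y$.

\begin{lemma}\label{elliptic}
The following hold in every parabolic space, with uniform constants.
\begin{enumerate}[(i)]
\item There is $c_0\ge1/C$ such that $\int\langle DG_y,Df\rangle\,d\mu=-c_0f(y)$ for all $y$ and all compactly supported Lipschitz $f$. If also $\Delta f\in L^\infty$, then $c_0f(y)=\int G_y\Delta f\,d\mu$.
\item If $|f|\le R^2$ and $|\Delta f|\le1$ on $B(x,4R)$, then $f$ is $CR$-Lipschitz on $B(x,R)$.
\item A non-negative harmonic function on $Z_\om$ with a zero vanishes identically.
\item If $f\ge0$ is $2$-Lipschitz on $Z_\om$, $f(x)=0$, and $|\Delta f|\le 2Q/T$ on $B(x,T/2)$, then $f\le Cr_x^2/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\int_{B(y,\e)}|DG_y|\,d\mu=O(\e)$. Cutting off near $y$ therefore shows that the integral vanishes when $f(y)=0$. So it equals $-c_0(y)f(y)$ for some number $c_0(y)$. The choice $f=(1-r_y)_+$ gives
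$$c_0(y)\ge\int_{B(y,1)}|Dr_y|^2\,d\mu\ge\frac1C\int_{B(y,1)}\|Dr_y\|^Q\,d\mu,$$
which is bounded below by the Poincar\'e inequality. By \eqref{loglip},
\begin{equation}\label{DG}
|DG_y-DG_{y'}|\le C\,d(y,y')R^{-Q}
\end{equation}
where $r_y$ and $r_{y'}$ are comparable to $R$. Testing with cutoffs at scale $R\to\infty$ shows that $c_0(y)=c_0(y')$. The last formula follows by using $\Psi(\max(r_y,\e))$ in place of $G_y$ and letting $\e\to0$.

(ii) We may take $R=1$. Let $\chi$ be a smooth function of $r_x$ that equals $1$ on $B(x,2)$ and $0$ outside $B(x,3)$. Then $\Delta\chi$ is bounded, by Proposition \ref{laplace}. Applying (i) to $\chi f$ and integrating by parts, we find for $y\in B(x,1)$ that
$$c_0f(y)=\int G_y\,\chi\Delta f\,d\mu-\int f\big(G_y\Delta\chi+2\langle D\chi,DG_y\rangle\big)\,d\mu .$$
This is Lipschitz in $y$, by \eqref{DG} and the bound $|G_y-G_{y'}|\le d(y,y')(r_y^{1-Q}+r_{y'}^{1-Q})$.

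(iii) Suppose $f(y)=0$. Let $\eta$ be smooth, with $\eta'<0$ on $[0,R)$ and $\eta=0$ on $[R,\infty)$. Applying (i) to $\eta(r_y)f$ gives
$$0=\int f\,\eta'(r_y)\,r_y^{1-Q}|Dr_y|^2\,d\mu+\int\eta(r_y)\,r_y^{1-Q}\langle Dr_y,Df\rangle\,d\mu .$$
The second integral is zero, as one sees by testing the harmonic function $f$ against a function of $\max(r_y,\e)$. Since $R$ is arbitrary, $Dr_y=0$ almost everywhere on $\{f>0\}$. So $r_y$ is constant on each component of $\{f>0\}$, for every zero $y$ of $f$. If there were such a component, taking $y$ in its boundary would give a contradiction.

(iv) We use a blow-up argument that is standard for obstacle problems. Take $T=1$, and suppose that the estimate with $C=n$ fails for some $f_n$ and $x_n$. Let $R_n$ be the largest radius with $\max_{\overline B(x_n,R_n)}f_n\ge nR_n^2$, so that $0<R_n\le2/n$. Divide the metric by $R_n$ and $f_n$ by $nR_n^2$. The new functions are at most $R^2$ on $\overline B(x_n,R)$ for $R>1$, and have maximum at least $1$ on $\overline B(x_n,1)$. Their Laplacians are $O(1/n)$ on $B(x_n,n/4)$. By (ii) and Lemma \ref{parabolic}(ii), they subconverge to a function that contradicts (iii).
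\end{proof}

\section{First derivatives of the distance}\label{first}

We can now pass from statements that hold almost everywhere to statements that hold everywhere. The next lemma combines the argument of Cheeger and Gromoll \cite{CG} with a duality between Busemann functions and derivatives of the distance, which appears in the work of Buyalo and Schroeder \cite{BS}.

If $\ell$ is a line in $(Z_\om,d)$ with $\ell(0)=x$, then $\ell^x(T)=\ell(1/T)$ defines a line in $(Z_x,d^x)$ with $\ell^x(0)=\om$. For $t=1/T$,
\begin{equation}\label{invline}
d^x(y,\ell^x(T))-|T|=\frac{d(y,\ell(t))-d(y,x)}{|t|\,d(x,y)} .
\end{equation}

\begin{lemma}\label{flat}
For every line $\ell$ we have $b^+_\ell=-b^-_\ell$, and this function is affine along all lines. If $y\ne x=\ell(0)$, then $\log r_y\circ\ell$ is differentiable at $0$, with derivative $b^+_{\ell^x}(y)$.
\end{lemma}

\begin{proof}
By Proposition \ref{laplace}, the functions $b^\pm_\ell$ are harmonic. Their sum is non-negative and vanishes on $\ell$, so it is zero by Lemma \ref{elliptic}(iii). Both are convex along lines, so both are affine along lines. By \eqref{invline}, the right and left derivatives of $\log r_y\circ\ell$ at $0$ are $b^+_{\ell^x}(y)$ and $-b^-_{\ell^x}(y)$, and these agree.
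\end{proof}

\begin{prop}\label{C1}
Let $\phi$ be a linear chart of $(Z_\om,d)$.
\begin{enumerate}[(i)]
\item The function $r_y$ is differentiable at every $x\ne y$. Its differential depends continuously on $x$ and $y$, and also on $(\om,d,\phi)$.
\item Every line is a $v$-line for some $v$. Up to additive constants, the Busemann functions are exactly the functions $\xi\circ\phi$ with $\|\xi\|=1$. In particular, $\phi$ is unique up to an affine isometry of $V$.
\item Put $P(x,y)=D(\log r_y)(x)$ and $P(x,\om)=0$. Then $P(x,\cdot)$ is a linear chart of $(Z_x,d^x)$ followed by a linear isometry $V\to V^*$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The derivative of $r_y$ at $x$ along a $v$-line does not depend on the $v$-line, since Lemma \ref{flat} applies to the past of one joined to the future of another. This derivative is continuous in all the data, including $v$. Indeed, the corresponding lines subconverge, and derivatives of convex functions converge wherever the limit function is differentiable. The derivative is linear in $v$ for almost every $x$, hence for every $x$. So $Dr_y$ has a continuous representative, and (D3) gives differentiability everywhere.

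(ii) By Lemma \ref{flat}, equality holds in \eqref{buslower}. Thus each $\xi\circ\phi$ with $\|\xi\|=1$ is a Busemann function, and $\phi$ is affine along any line $\ell$. Let $v$ be the velocity of $\phi\circ\ell$, so that $\|v\|\le1$. The differential of $r_{\ell(1)}$ at $\ell(0)$ has norm at most $1$ and takes the value $-1$ on $v$. Hence $\|v\|=1$, and $\ell$ is a $v$-line.

(iii) Take a linear chart $\phi'$ of $(Z_x,d^x)$ with $\phi'(\om)=0$. For each unit $v$, the function $P(x,\cdot)v$ is a Busemann function of $Z_x$ by Lemma \ref{flat}. By (ii), it equals $\xi_v\circ\phi'$ with $\|\xi_v\|=1$. The map $v\mapsto\xi_v$ extends to a linear isometry $V\to V^*$, and its transpose is the required one.
\end{proof}

\begin{lemma}\label{mixed}
Let $\phi'$ be a linear chart of any parabolic space $(Z_{\om'},d')$. For $x\in Z_\om$ and $y\in Z_{\om'}\setminus\{x\}$, the map $P(x,\cdot)$ is differentiable at $y$ with respect to $\phi'$. Its derivative $M(x,y)\colon V\to V^*$ is continuous in $(x,y)$, and it is a linear isometry multiplied by $\lim_{z\to y}d^x(y,z)/d'(y,z)$.
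\end{lemma}

\begin{proof}
Fix a unit $v$, and let $h=P(x,\cdot)v$. By Proposition \ref{C1}(iii), there are points $z^\pm$ with $d^x(y,z^\pm)=1$ and $h(z^\pm)=h(y)\pm1$. Then
$$1-d^x(\cdot,z^+)\le h-h(y)\le d^x(\cdot,z^-)-1,$$
with equality at $y$. Each $d^x(\cdot,z)$ is a constant multiple of $d'(\cdot,z)/d'(\cdot,x)$, where a factor involving $\om'$ is omitted. So the outer functions are differentiable at $y$, and necessarily have the same differential. Hence $h$ is differentiable, and
$$Dh(y)=P'(y,x)-P'(y,z^+),$$
where $P'$ is defined from $\phi'$. If $(x_n,y_n)\to(x,y)$, then the points $z_n^+$ subconverge in $Z\setminus\{x,y\}$ to an admissible choice of $z^+$. This proves continuity. The last assertion holds because $\Lip h\equiv1$ in the metric $d^x$.
\end{proof}

\begin{corollary}
The normed space $V$ is Euclidean.
\end{corollary}

\begin{proof}
Let $\|v\|=\|\xi\|=\xi(v)=1$, and let $\ell$ be a $v$-line with $\ell(0)=x$. For $t>0$, the function $r_{\ell(t)}+\xi\circ\phi$ has a minimum at $x$, so $P(x,\ell(t))=-\xi/t$. Lemma \ref{mixed}, with $\phi'=\phi$ and $y=\ell(1)$, then gives a linear isometry $M\colon V\to V^*$ with $Mv=\xi$.

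Let $E\subset B\subset E'$ be the John and L\"owner ellipsoids of the unit ball $B$ of $V$. Then $M(E')$ is the L\"owner ellipsoid of the polar body $B^\circ$, which is $E^\circ$. If $v\in\partial E\cap\partial B$, then $\xi\in\partial E^\circ$, and so $v\in\partial E'$. By John's theorem, such contact points span $V$. The non-negative quadratic form $|\cdot|_E^2-|\cdot|_{E'}^2$ vanishes on them, so $E=E'$.
\end{proof}

From now on $V=V^*=\R^k$. We write $\nabla f$ for $Df$ and $\partial_vf$ for $v\cdot\nabla f$. The map $\phi^x=P(x,\cdot)$ is a linear chart of $(Z_x,d^x)$, which we call the \emph{dual chart}, and $P^x$ denotes the function defined from it as in Proposition \ref{C1}(iii). If $\ell$ is a $v$-line with $\ell(0)=x$, then $\phi^x(\ell(t))=-v/t$, and
\begin{equation}\label{busemann}
d(y,\ell(t))=|t|\mp v\cdot(\phi(y)-\phi(x))+o(1)\qquad\text{as }t\to\pm\infty.
\end{equation}
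So $s\mapsto\ell(-1/s)$ is a $v$-line for $\phi^x$. Differentiating $\log d^x(\cdot,y)$ along it at $s=0$ gives
\begin{equation}\label{duality}
P^x(\om,y)=\phi(y)-\phi(x).
\end{equation}

We next control the error in \eqref{busemann}.

\begin{lemma}\label{qT}
Let $\ell$ be a $v$-line with $\ell(0)=x$, and for $T>0$ put
$$q_{\ell,T}=T\big(r_{\ell(T)}-T+v\cdot(\phi-\phi(x))\big).$$
Then $0\le q_{\ell,T}\le Cr_x^2$, and $q_{\ell,T}$ is $CR$-Lipschitz on $B(x,R)$ when $T\ge8R$. As $T\to\infty$, we have $\nabla r_{\ell(T)}\to-v$ locally uniformly, and every subsequential limit $q$ of $q_{\ell,T}$ satisfies $\Delta q=Q-1$.
\end{lemma}

\begin{proof}
Away from $\ell(T)$ we have $\Delta q_{\ell,T}=(Q-1)T|\nabla r_{\ell(T)}|^2/r_{\ell(T)}$. The two bounds follow from parts (iv) and (ii) of Lemma \ref{elliptic}. The second bound gives $\nabla r_{\ell(T)}+v=O(1/T)$ on bounded sets, and hence $\Delta q_{\ell,T}\to Q-1$.
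\end{proof}

Apply this to $\ell^x$, which is a $(-v)$-line for $\phi^x$. By \eqref{invline},
\begin{equation}\label{taylor}
q_{\ell^x,1/t}(y)=\frac{r_y(\ell(t))-r_y(x)-t\,\partial_vr_y(x)}{t^2\,r_y(x)} .
\end{equation}
The numerator thus lies between $0$ and $Ct^2/r_y(x)$. Consequently, for every line $\ell$, the function $r_y\circ\ell$ is $C^{1,1}$ away from $y$, and
\begin{equation}\label{C11}
0\le(r_y\circ\ell)''\le C/r_y\circ\ell .
\end{equation}

\section{Second derivatives of the distance}\label{second}

In this section we upgrade \eqref{C11} to an exact equation. Since lines may still branch, we first relate derivatives along lines to weak derivatives.

\subsection{Weak derivatives}
Fix a linear chart and a unit vector $v$. Harmonicity of the chart means that $\int\partial_v\chi\,d\mu=0$ for all compactly supported Lipschitz $\chi$. We say that $\partial_vg=h$ \emph{weakly} if $\int g\,\partial_v\chi\,d\mu=-\int h\chi\,d\mu$ for all such $\chi$. Let $\cL_v$ be the class of continuous functions on $Z_\om$ that are Lipschitz along $v$-lines, uniformly on bounded sets.

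\begin{lemma}\label{super}
\begin{enumerate}[(i)]
\item There are probability measures $\pi_x$, on the $v$-lines with $\ell(0)=x$, such that $\pi=\int\pi_x\,d\mu(x)$ is invariant under the shifts $\ell\mapsto\ell(\cdot+t)$.
\item If $g\in\cL_v$, then $(g\circ\ell)'(0)$ exists for $\pi$-almost every $\ell$, and $g$ has the weak derivative $\partial_vg(x)=\int(g\circ\ell)'(0)\,d\pi_x(\ell)$.
\item Let $g_1,g_2,\ldots\in\cL_v$ have continuous weak derivatives $h_j=\partial_vg_j$. Then through every point there is a $v$-line $\ell$ with $(g_j\circ\ell)'=h_j\circ\ell$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $0\le\chi_n\le1$ be compactly supported Lipschitz functions that equal $1$ on an exhausting sequence of balls. By (D2), the formula $T_n(f\,dg)=\int\chi_nf\,\partial_vg\,d\mu$ defines a metric current in the sense of \cite{AK}. Its boundary is $-(\partial_v\chi_n)\mu$, and its mass is $\mathbf M(T_n)=\int\chi_n\,d\mu=T_n(d(v\cdot\phi))$. It follows that $\mathbf M(T_n-S)\ge\mathbf M(T_n)$ whenever $\partial S=0$, so $T_n$ is acyclic.

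Paolini and Stepanov \cite[Theorem 5.1]{PS} proved that an acyclic normal $1$-current in a complete separable space is an integral of arcs, with no cancellation of mass or of boundary. Let $\eta_n$ be the resulting measure on arcs $\theta$, parametrized by arclength. Since the mass is attained on $d(v\cdot\phi)$, almost every $\theta$ is a segment of a $v$-line. Its endpoints lie in the support of $\partial_v\chi_n$, and
$$\iint f(\theta(t))\,dt\,d\eta_n(\theta)=T_n(f\,d(v\cdot\phi))=\int f\chi_n\,d\mu .$$
Extend each arc by constants, and push $dt\,d\eta_n$ forward under $(\theta,t)\mapsto\theta(t+\cdot)$. This gives measures on the space of $1$-Lipschitz curves $\R\to Z_\om$ whose marginals at time $0$ are $\chi_n\mu$. Evaluation at time $0$ is a proper map, so they subconverge vaguely to a measure $\pi$ with marginal $\mu$. The endpoints escape to infinity, so $\pi$ is shift invariant and is carried by $v$-lines.

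(ii) The derivative exists almost everywhere by shift invariance and Fubini's theorem. The formula comes from differentiating the constant function $t\mapsto\int(\chi g)(\ell(t))\,d\pi$ at $0$.

(iii) Fix a point $x_0$, a small ball $B$ about it, and $\delta>0$. Construct a random ray $\ell$ as follows. Its initial point is uniformly distributed in $B$. If it is at $x$ at time $i\delta$, it continues for time $\delta$ along a line drawn from $\pi_x$. By shift invariance, the law of each $\ell(i\delta)$ is at most $\mu/\mu(B)$. For $g=g_j$ and $h=h_j$, put
$$h^\delta(x)=\frac1\delta\int\big(g(\ell'(\delta))-g(x)\big)\,d\pi_x(\ell').$$
By (ii), $h^\delta\to h$ in $L^1_{\rm loc}$ as $\delta\to0$. The sequence
$$g(\ell(n\delta))-g(\ell(0))-\delta\sum_{i<n}h^\delta(\ell(i\delta))$$
is a martingale. For $n\delta\le T$ its increments are $O(\delta)$, so its maximum is $O(\sqrt\delta)$ in $L^2$. Therefore
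$$\sup_{t\le T}\Big|g(\ell(t))-g(\ell(0))-\int_0^th(\ell(s))\,ds\Big|\to0$$
in probability as $\delta\to0$. So for each $n$ there is a ray, starting within $1/n$ of $x_0$, for which this supremum is less than $1/n$ whenever $j,T\le n$. A limit of these rays is the future half of the required line. The same argument for $-v$ gives the past half.
\end{proof}

Using cutoffs, we may also apply (ii) on open subsets. We write $\Hess f(v)$ for the weak derivative $\partial_v(\partial_vf)$. By its definition, this is a quadratic form in $v$ with trace $\Delta f$. By \eqref{C11}, we have $|\Hess G_z|\le Cr_z^{-Q}$ away from $z$.

\subsection{A Liouville theorem}
The following lemma is proved by a version of Hopf's argument from ergodic theory.

\begin{lemma}\label{liouville}
Let $f$ be harmonic on $Z_\om$, with at most quadratic growth. Then $\partial_vf\in\cL_v$ for all $v$, and $\Hess f$ is bounded. For almost every $\om$, every such $f$ has constant Hessian.
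\end{lemma}

\begin{proof}
Fix $x$, and let $\chi_R$ be a fixed smooth function of $r_x/R$ that equals $1$ on $B(x,R)$ and $0$ outside $B(x,2R)$. The function $h_R=\Delta(\chi_Rf)$ is supported in $A(x,R)=\{R\le r_x\le2R\}$. By Lemma \ref{elliptic}(ii), it stays bounded as $R\to\infty$. Since $G_y(z)=G_z(y)$, Lemma \ref{elliptic}(i) gives
\begin{equation}\label{rep}
c_0f=\int_{A(x,R)}G_z\,h_R(z)\,d\mu(z)\qquad\text{on }B(x,R).
\end{equation}
The first assertion follows from this and \eqref{C11}.

Let $[F]_{x,s}$ be the average of $F$ with respect to the weight $(s^2-r_x^2)_+^2\,\mu$. Using the metric $d_\om$, define for $0<\delta<1/2$
$$\e_\delta(\om,x,R)=\int_{A(x,R)}\ \sup_{0<s\le\delta R}\big\|[\Hess G_z]_{x,s}-[\Hess G_z]_{x,\delta R}\big\|\,d\mu(z).$$
This does not depend on the linear chart, and it is a uniformly bounded, $\Gamma$-invariant function on $\cG$. It is Borel: after an integration by parts, the averages involve only first derivatives of distances, so Proposition \ref{C1}(i) applies. By the theorems of Lebesgue and Fubini, $\e_\delta\to0$ almost everywhere as $\delta\to0$. Hence $\e_\delta\to0$ in $L^1(\cG/\Gamma,\nu)$. Since scaling preserves $\nu$, the functions $\e_\delta(\om,x,\delta^{-2}R)$ also tend to $0$ in $L^1(\cG/\Gamma,\nu)$. So there are $\delta_n\to0$ and $R>0$ such that, for almost every $\om$,
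$$\e_{\delta_n}(\om,x,\delta_n^{-2}R)\to0\qquad\text{for almost every }x .$$
For such $\om$, formula \eqref{rep} with radius $\delta_n^{-2}R$ shows that
$$\Hess f(x)=\lim_{n\to\infty}[\Hess f]_{x,R/\delta_n}$$
for almost every $x$. As $\Hess f$ is bounded and $R/\delta_n\to\infty$, the limit does not depend on $x$.
\end{proof}

\subsection{The Hessian equation}

\begin{prop}\label{hessian}
There is a function $K\colon\R^k\times\R^k\to[0,\infty)$, quadratic in each variable and depending only on $v\wedge w$, with the following property. Every parabolic space has a linear chart in which, through each point and for each unit $v$, there is a $v$-line $\ell$ such that
\begin{equation}\label{ode}
(r_y\circ\ell)''=\frac{K(v,\nabla r_y)}{r_y}\circ\ell\qquad\text{away from $y$, for all }y .
\end{equation}
If a chart has this property, then so do its dual charts.
\end{prop}

We call such charts \emph{adapted}, and such lines \emph{regular}.

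\begin{proof}
First fix a point $\om$ for which the last conclusion of Lemma \ref{liouville} holds, a linear chart $\phi$ of $Z_\om$, and a unit vector $v$. Choose finitely many unit vectors $w$ such that a quadratic form is determined by its values on them, and a $w$-line $\ell_w$ for each. Let $Y\subset Z_\om$ be a countable dense set containing the points $\ell_w(n)$, $n\in\mathbb N$.

For $\pi$-almost every $v$-line $\ell$, with $x=\ell(0)$, all the functions $r_y\circ\ell$ with $y\in Y$ are twice differentiable at $0$. By \eqref{taylor} and Lemma \ref{qT}, the functions $q_{\ell^x,T}$ then converge on all of $Z_x$ as $T\to\infty$. Let $H_{x,v}$ be twice the $\pi_x$-average of the limit. For almost every $x$, this is a non-negative function on $(Z_x,d^x)$ with constant Laplacian $2(Q-1)$. By Lemma \ref{super}(ii),
$$\Hess r_y(v)(x)=r_y(x)H_{x,v}(y)\qquad\text{for }y\in Y .$$
Complete $v$ to an orthonormal basis, do the same for each basis vector, and add. Proposition \ref{laplace} gives the key estimate
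\begin{equation}\label{trace}
0\le H_{x,v}\le(Q-1)|\phi^x|^2 .
\end{equation}

Now $H_{x,v}-\frac{Q-1}k|\phi^x|^2$ is harmonic on $Z_x$. So for almost every $x$, Lemma \ref{liouville} shows that $H_{x,v}$ has a constant Hessian, say $2S_x$. Given $y\in Z_x$, write $\phi^x(y)=t_0w$ with $|w|=1$. By Lemma \ref{super}(iii), there is a $w$-line through $y$ along which $H_{x,v}$ has second derivative $2S_x(w)$. Parametrize it so that $\phi^x=tw$. Then \eqref{trace} forces $H_{x,v}=S_x(w)t^2$ on this line. Thus $H_{x,v}=S_x\circ\phi^x$, that is,
$$\Hess r_y(v)(x)=\frac{S_x(\nabla r_y(x))}{r_y(x)}\qquad\text{for $y\in Y$ and almost every }x.$$

Take $y=\ell_w(n)$ and let $n\to\infty$. By Lemma \ref{qT}, a subsequential limit $q$ of $q_{\ell_w,n}$ satisfies $\Hess q(v)(x)=S_x(w)$. But $q$ has constant Laplacian and quadratic growth, so its Hessian is constant by the choice of $\om$. Hence $S_x$ is almost everywhere equal to a fixed form $K(v,\cdot)\geq 0$. By continuity,
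$$\Hess r_y(v)=K(v,\nabla r_y)/r_y$$
holds weakly away from $y$, for every $y$. The left side is quadratic in $v$, and $\nabla r_y$ is continuous and takes all unit values. So $K$ extends to a function that is quadratic in $v$.

The functions $\partial_v(r_y^4)$ lie in $\cL_v$. Their weak derivatives are $4r_y^2\big(3(\partial_vr_y)^2+K(v,\nabla r_y)\big)$, which are continuous even at $y$. Lemma \ref{super}(iii) now gives \eqref{ode} for $y\in Y$, and hence for all $y$. The integrated form of \eqref{ode} is preserved by $\Gamma$, by scaling, and by limits. So every parabolic space has an adapted chart, with the same $K$.

Taking $y$ on $\ell$ in \eqref{ode} gives $K(v,v)=0$. Since $K\ge0$, it follows that $K(v,w+sv)=K(v,w)=K(v+sw,w)$ for all $s$. These substitutions generate $\mathrm{SL}_2(\R)$, so $K$ depends only on $v\wedge w$. In particular, it is symmetric.

Finally, let $\phi$ be adapted. By uniqueness of charts, $\phi^x$ is adapted for some rotation $K'$ of $K$. If $\ell$ is a regular $v$-line with $\ell(0)=x$, then $q_{\ell^x,T}\to\frac12K(v,\phi^x)$ by \eqref{taylor}. Along a regular $w$-line of $Z_x$, the second derivative of $q_{\ell^x,T}$ tends locally uniformly to $K'(w,v)$, by Lemma \ref{qT}. Therefore $K'(w,v)=K(v,w)=K(w,v)$.
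\end{proof}

\section{A curvature bound}\label{curv}

On orthonormal pairs, $K$ equals $1$ in Euclidean space and $3$ in the first Heisenberg group. We show that larger values are incompatible with finite dimension.

\begin{prop}\label{three}
For all $v$ and $w$, we have $K(v,w)\le3\big(|v|^2|w|^2-(v\cdot w)^2\big)$.
\end{prop}

\begin{proof}
We may assume that $k\ge2$. Let $c$ be the maximum of $K$ on orthonormal pairs, attained on a plane $U$, and suppose that $c>3$. Write $K(v,w)=K_vw\cdot w$ with $K_v$ symmetric. If $v,w$ is an orthonormal basis of $U$, then $K_vv=0$, and $K_vw=cw$ by maximality. In particular, $K_v$ preserves $U$.

\smallskip
\emph{Step 1: a system of equations.} Take an adapted chart $\phi$ of a parabolic space $(Z_{y_0},d)$, with $\phi(x_0)=0$. Let $d'=d^{x_0}$ and $\phi'=\phi^{x_0}$. For $x$ near $x_0$ and $y$ near $y_0$, put
$$u(x,y)=\log\frac{d(x,y)}{d(x_0,y)}=\log\frac{d'(x,y)}{d'(x,y_0)},$$
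with $u=0$ if $x=x_0$ or $y=y_0$. We differentiate in $x$ using $\phi$, and in $y$ using $\phi'$. The two gradients of $u$ are $P=P(x,y)$ and $P'=P^{x_0}(y,x)$. By Lemma \ref{mixed}, the $y$-derivative of $P$ is $M=e^{-2u}O$, where $O(x,y)$ is a continuous orthogonal matrix. By equality of continuous mixed partials along pairs of lines, the $x$-derivative of $P'$ is $M^T$. Using \eqref{duality}, we have
\begin{equation}\label{initial}
(P,P',O)=(\phi'(y),0,I)\ \text{ if }x=x_0,\qquad (P,P',O)=(0,\phi(x),I)\ \text{ if }y=y_0 .
\end{equation}
We stay in neighborhoods of $x_0$ and $y_0$, with disjoint closures, on which $\|O-I\|\le1/10$.

Let $x(t)$ move on a regular $v$-line of $Z_{y_0}$, and $y(s)$ on a regular $w$-line of $Z_{x_0}$. Equation \eqref{ode} reads $\partial_t(v\cdot P)=K(v,P)-(v\cdot P)^2$. Integrating in $t$ and differentiating in $y$ gives $\partial_t(M^Tv)=2M^T(K_vP-(v\cdot P)v)$. The same holds with the roles of $x$ and $y$ exchanged. Since $\partial_tu=v\cdot P$ and $\partial_su=w\cdot P'$, we arrive at
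\begin{equation}\label{system}
\begin{aligned}
\partial_tP'&=e^{-2u}O^Tv,&\qquad\partial_t(O^Tv)&=2O^TK_vP,\\
\partial_sP&=e^{-2u}Ow,&\qquad\partial_s(Ow)&=2OK_wP'.
\end{aligned}
\end{equation}

\emph{Step 2: reduction to the plane $U$.} Identify $U$ with $\CC$. An \emph{$x$-path} is a short concatenation of finitely many segments of regular lines in $Z_{y_0}$, starting at $x_0$, with directions in $\{\pm1,\pm i\}$. A \emph{$y$-path} is defined likewise in $Z_{x_0}$, starting at $y_0$, with directions $e^{\pm i\pi/4}$. We claim that along any pair of such paths,
\begin{equation}\label{planar}
P\in U,\qquad P'\in U,\qquad OU=U .
\end{equation}

The corners of the paths cut the $(t,s)$-domain into rectangles. By \eqref{initial} and induction, it suffices to treat a rectangle on whose left and bottom sides \eqref{planar} holds. Place the origin at its lower left corner, and let $v$ and $w$ be the two directions. With $\perp$ denoting the component normal to $U$, set
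$$n(t,s)=|P^\perp|+|P'^\perp|+|(Ow)^\perp|+|(O^Tv)^\perp| .$$
Because $v$ and $w$ are transverse and $O$ is close to $I$, the vector $w$ and the projection of $O^Tv$ to $U$ form a uniformly non-degenerate basis of $U$. The matrix $O$ sends each of them to within distance $n$ of $U$. So $|(O\zeta)^\perp|\le Cn|\zeta|$ for $\zeta\in U$, and similarly for $O^T$. As $K_v$ and $K_w$ preserve $U$, the system \eqref{system} yields
$$n(t,s)\le C\int_0^tn(t',s)\,dt'+C\int_0^sn(t,s')\,ds' .$$
Thus the maximum of $e^{-3C(t+s)}n$ is at most two thirds of itself. Hence $n=0$, which proves \eqref{planar}.

\smallskip
\emph{Step 3: iterated integrals.} We may now write $O|_U=e^{i\theta}$ and $z=P(x(t),y(s))\in\CC$. Since $K_vz=c\,\mathrm{Im}(z\bar v)\,iv$, the system \eqref{system} gives
$$\partial_sz=e^{-2u+i\theta}w,\qquad\partial_tu=\mathrm{Re}(z\bar v),\qquad\partial_t\theta=-2c\,\mathrm{Im}(z\bar v).$$
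Therefore $\partial_t\partial_sz=\big((c-1)v\bar z-(c+1)\bar vz\big)\partial_sz$. Reparametrize the $y$-path on $[0,1]$. We have shown that the plane curve $s\mapsto z(t,s)$, which starts out as $\phi'\circ y$, evolves in $t$ along the vector field
$$W_v(z)(s)=\int_0^s\big((c-1)v\bar z-(c+1)\bar vz\big)\,dz .$$
This is a bounded quadratic vector field on the Banach space of Lipschitz curves $z\colon[0,1]\to\CC$ with $z(0)=0$. So it has a smooth local flow.

Consider the functionals $I_m(z)=\int_0^1\bar z^m\,dz$ for $m\ge0$. The operator $W=\frac12(W_1-iW_i)$ extracts the coefficient of $v$ from a derivative along $W_v$. That coefficient is $-\frac{c+1}2\bar z^2$ for $\bar z$, and $(c-1)\bar z\,dz$ for $dz$. Hence
\begin{equation}\label{ladder}
WI_m=\Big(c-1-\frac{m(c+1)}2\Big)I_{m+1}.
\end{equation}
Because $c>3$, the factor is positive for $m=0,1$ and negative for $m\ge2$. So each $I_m$ is a multiple of $W^mI_0$. It is therefore a linear combination of derivatives, at $\mathbf t=0$, of the functionals $F_{\mathbf t}$ obtained by flowing along a sequence of the fields $W_1,W_i$ for times $\mathbf t=(t_1,\dots,t_m)$ and then applying $I_0$. Now $I_0(z)=z(1)$, so
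\begin{equation}\label{factor}
F_{\mathbf t}(\phi'\circ y)=P(x_{\mathbf t},y(1)),
\end{equation}
where $x_{\mathbf t}$ is the endpoint of an $x$-path that can be chosen independently of the $y$-path.

\smallskip
\emph{Step 4: the dimension count.} Take an integer $N>Q$. Let $z^0$ be a short polygonal curve with vertices $z_0=0,z_1,\dots,z_{2N+1}$, whose edges have directions $e^{i\pi/4}$ and $e^{-i\pi/4}$ alternately, beginning with the former. For small $\lambda\in\R^N$, obtain $z^\lambda$ by adding $\lambda_je^{i\pi/4}$ to the vertices $z_{2j-1}$ and $z_{2j}$, for each $j$. The directions of the edges are unchanged, so $z^\lambda=\phi'\circ y^\lambda$ for some $y$-path $y^\lambda$. A variation $\dot z$ that fixes the endpoints changes $I_m$ at the rate $\int m\bar z^{m-1}(\dot{\bar z}\,dz-\dot z\,d\bar z)$. This gives
$$\frac{\partial}{\partial\lambda_j}I_m(z^\lambda)\Big|_{\lambda=0}=-2e^{i\pi/4}\big(\bar z_{2j}^m-\bar z_{2j-1}^m\big).$$
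The vertices are distinct. By Vandermonde's determinant, no non-zero vector of $\R^N$ is annihilated by all these differentials. By Step 3, the same is true of the differentials at $0$ of the smooth functions $\lambda\mapsto F_{\mathbf t}(z^\lambda)$. We can therefore select $N$ of their real and imaginary parts that define a local diffeomorphism of $\R^N$.

By \eqref{factor}, this local diffeomorphism is the composition of $\lambda\mapsto y^\lambda(1)$ with a Lipschitz map from a neighborhood of $y_0$ in $Z$ to $\R^N$. The image of that Lipschitz map thus has interior. Hence $Q\ge N$, a contradiction.
\end{proof}

\section{Homogeneity of parabolic spaces}\label{homog}

Given $(\om,x,y)\in\Tri(Z)$, choose a parabolic metric $d$ and a linear chart $\phi$ on $Z_\om$, and set
$$p=\frac{\phi(x)-\phi(y)}{d(x,y)},\qquad\xi=\nabla r_y(x),\qquad a=|p|,\quad b=|\xi|,\quad\sigma=p\cdot\xi .$$
By Proposition \ref{C1}, the numbers $a$, $b$ and $\sigma$ do not depend on the choices. They are continuous $\Gamma$-invariant functions on $\Tri(Z)$, bounded by $1$. If we exchange $\om$ and $x$ and use the dual chart, then by \eqref{duality} the pair $(p,\xi)$ becomes $(-\xi,-p)$. So \emph{this exchange preserves $\sigma$ and interchanges $a$ and $b$}. We shall prove that $a=b$, by playing a pointwise inequality against an integral identity.

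\begin{lemma}\label{maxp}
We have $\sigma\ge a^4$ on $\Tri(Z)$.
\end{lemma}

\begin{proof}
Let $F=a^4-\sigma$ and $N=F_+/(1-\sigma)^{3/4}$, with $N=0$ where $\sigma=1$. Since $F\le1-\sigma$, the function $N$ is continuous. By cocompactness it attains its maximum, at a triple $(\om,x,y)$. Suppose that the maximum is positive. Then $a>0$ there. Also $b\le a$, for otherwise exchanging $\om$ and $x$ would increase $N$.

Use an adapted chart, put $v=p/a$, and move $x$ along a regular $v$-line, parametrized so that $\phi(x)-\phi(y)=tv$. With $r=d(x,y)$, we have $a=t/r$ and $\sigma=ar'$. Let a dot denote the operator $t\,\frac{d}{dt}$. Then $(a^4)^{\textstyle\cdot}=4a^4(1-\sigma)$. By \eqref{ode} and Proposition \ref{three}, $rr''\le3(b^2-r'^2)$. So at the maximum point,
$$\dot\sigma=\sigma(1-\sigma)+a^2rr''\le\sigma-4\sigma^2+3a^4=4\sigma(1-\sigma)+3F .$$
In the identity
$$\frac{\dot N}N=\frac{4a^4(1-\sigma)}F-\Big(\frac1F-\frac3{4(1-\sigma)}\Big)\dot\sigma,$$
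the bracket is positive. Inserting the bound for $\dot\sigma$, we obtain
$$\frac{\dot N}N\ge1-\sigma+\frac{9F}{4(1-\sigma)}>0 .$$
This contradicts maximality.
\end{proof}

\begin{prop}\label{symmetry}
We have $a=b$. Consequently, $a$ is invariant under all permutations of the triple.
\end{prop}

\begin{proof}
The measure
$$dm=\frac{d\mu_0(\om)\,d\mu_0(x)\,d\mu_0(y)}{\big(\rho(\om,x)\rho(x,y)\rho(y,\om)\big)^Q}=d_\om(x,y)^{-Q}\,d\mu_\om(x)\,d\mu_\om(y)\,d\mu_0(\om)$$
on $\Tri(Z)$ has full support, and it is invariant under $\Gamma$ and under permutations. Choose a compactly supported Lipschitz function $\eta\ge0$ on $\Tri(Z)$ with $\sum_{g\in\Gamma}\eta\circ g=1$. For $\Gamma$-invariant $f$, put $\E f=\int f\eta\,dm$. This does not depend on $\eta$, so it is invariant under permutations.

Let $\cD f=r_y\nabla r_y\cdot\nabla f$, where the gradients are taken in the variable $x\in Z_\om$. This operator commutes with $\Gamma$. Since $r_y^{1-Q}\nabla r_y=\nabla G_y$ and $G_y$ is harmonic away from $y$, we have $\int\cD(\eta a^2)\,dm=0$. Also,
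$$\int a^2\,\cD\eta\,dm=\sum_g\int(\eta\circ g)\,a^2\,\cD\eta\,dm=\int\eta\,a^2\,\cD\Big(\sum_g\eta\circ g^{-1}\Big)\,dm=0 .$$
Hence $\E[\cD(a^2)]=0$. Direct calculation gives $\cD(a^2)=2\sigma-2a^2b^2$, so $\E[a^2b^2]=\E\sigma$. Using $\E[b^4]=\E[a^4]$ and Lemma \ref{maxp}, we conclude that
$$\E\big[(a^2-b^2)^2\big]=2\,\E[a^4-\sigma]\le0 .$$
Thus $a=b$, which says that $a$ is symmetric in $\om$ and $x$. It is symmetric in $x$ and $y$ by definition.
\end{proof}

Fix a parabolic space and a linear chart, and define
$$\tau(x,y)=d(x,y)^4-|\phi(x)-\phi(y)|^4 .$$
This function has jointly continuous gradients $\nabla_x\tau$ and $\nabla_y\tau$, including on the diagonal. So the chain rule applies to it along pairs of Lipschitz curves.

\begin{lemma}\label{tau}
We have $\nabla_x\tau=\nabla_y\tau$, and both vanish when $\phi(x)=\phi(y)$.
\end{lemma}

\begin{proof}
Let $x\ne y$, and write $h=\phi(x)-\phi(y)$. The equality $a=b$ says that $|P(x,y)|=|P(y,x)|=|h|/d(x,y)^2$. This gives the second assertion. For a third point $z$, compute the two sides of $a(x,y,z)=a(y,x,z)$ in the charts $\phi^x$ and $\phi^y$. The result is
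$$|P(x,y)-P(x,z)|^2\,d(x,z)^4=|P(y,x)-P(y,z)|^2\,d(y,z)^4 .$$
Take $z=\ell(t)$ on a $v$-line, and let $t\to\infty$. By Lemma \ref{qT}, both $P(x,z)$ and $P(y,z)$ equal $-v/t+o(1/t)$. By \eqref{busemann}, $d(x,z)/d(y,z)=1-v\cdot h/t+o(1/t)$. Comparing the terms of order $1/t$ for every $v$, we get
$$P(x,y)-P(y,x)=2|P(x,y)|^2h=\frac{2|h|^2h}{d(x,y)^4}.$$
Therefore $(\nabla_x-\nabla_y)\,d^4=8|h|^2h=(\nabla_x-\nabla_y)|h|^4$.
\end{proof}

\begin{prop}\label{transitive}
The isometry group of every parabolic space is transitive.
\end{prop}

\begin{proof}
By Lemma \ref{tau}, two Lipschitz lifts of the same curve in $\R^k$ stay at constant distance from each other. In particular, lifts are unique. By a \emph{path} we now mean a Lipschitz curve in $\R^k$, up to translation. Let $x\cdot\alpha$ be the endpoint of the lift of the path $\alpha$ that starts at $x$. Concatenation of paths corresponds to composition, and the reversed path $\alpha^{-1}$ acts as the inverse of $\alpha$. By quasiconvexity, every point has the form $x\cdot\alpha$. Writing $-\alpha$ for the image of $\alpha$ under $-I$, we obtain from Lemma \ref{tau} that
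\begin{align}
d(x\cdot\alpha,y\cdot\alpha)&=d(x,y)\qquad\text{if }\phi(x)=\phi(y),\label{fiber}\\
\tau(x\cdot\alpha,y\cdot(-\alpha))&=\tau(x,y)\qquad\text{for all }x,y.\label{opposite}
\end{align}

Let $\gamma$ be a closed path. Taking $y=x$ in \eqref{opposite} shows that $\gamma$ and $-\gamma$ act in the same way. Apply this also to $\beta\gamma\beta^{-1}$, where $\beta$ is a straight segment, so that $-\beta=\beta^{-1}$. We find that $\beta\gamma\beta^{-1}$ and $\beta^{-1}\gamma\beta$ act in the same way. In other words, the action of $\gamma$ commutes with that of $\beta^2$, and hence with that of every polygonal path. By uniqueness of lifts and the Arzel\`a--Ascoli theorem, $x\cdot\alpha$ is continuous in $x$ and under uniform convergence of uniformly Lipschitz paths. So the action of $\gamma$ commutes with that of every path $\alpha$. By \eqref{fiber},
$$d(x\cdot\alpha,x\cdot\alpha\gamma)=d(x\cdot\alpha,x\cdot\gamma\alpha)=d(x,x\cdot\gamma).$$
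Thus $d(x,x\cdot\gamma)$ is independent of $x$ when $\gamma$ is closed.

For an arbitrary path $\alpha$, let $\beta$ be the segment with half its displacement, and put $x'=x\cdot\beta$. By \eqref{opposite},
$$\tau(x,x\cdot\alpha)=\tau(x',x'\cdot\beta^{-1}\alpha\beta^{-1}),$$
and $\beta^{-1}\alpha\beta^{-1}$ is closed. So $d(x,x\cdot\alpha)$ is independent of $x$ for every $\alpha$. The same then holds for $d(x\cdot\alpha,x\cdot\alpha')$, for any two paths. Consequently, for any points $x_1$ and $x_2$, the rule $x_1\cdot\alpha\mapsto x_2\cdot\alpha$ defines a surjective isometry that takes $x_1$ to $x_2$.
\end{proof}

\section{Rigidity for actions of minimal Hausdorff dimension}\label{mainproof}

It remains to recognize the space. We use the following two results, the first of which builds on the classification of doubly transitive Lie groups.

\begin{theorem}[Freeman--Le Donne \cite{FL}, Theorem 1.2]\label{FLthm}
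Let $Y$ be an unbounded, locally compact, complete and connected metric space. Suppose that the M\"obius group of $Y\cup\{\infty\}$ is transitive on ordered pairs of distinct points. Then $Y$ is isometric to $(\partial S\setminus\{\infty\},d_S^\alpha)$, where $S$ is a rank-one symmetric space, $d_S$ is its parabolic visual metric, and $0<\alpha\le1$.
\end{theorem}

\begin{theorem}[Bourdon \cite{Bou96}, Theorem 0.1]\label{extension}
Let $S$ be a rank-one symmetric space and $X$ a $\CAT(-1)$ space. Every M\"obius embedding $\partial S\to\partial X$ is the boundary map of an isometric embedding $S\to X$.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{mobthm}}]
An isometry of $(Z_\om,d_\om)$ extends to a M\"obius homeomorphism of $Z$ that fixes $\om$. By Proposition \ref{transitive}, the stabilizer of \emph{every} point in the M\"obius group of $Z$ is transitive on the remaining points. So this group is transitive on ordered pairs, and Theorem \ref{FLthm} applies to $Y=Z_\om$. Since $Z_\om$ contains non-constant rectifiable curves, $\alpha=1$. The isometry $Z_\om\to\partial S\setminus\{\infty\}$ extends to a M\"obius equivalence $Z\to\partial S$.
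\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mainthm}}]
Equip $Z=\Lambda(\Gamma)$ with a visual metric. It is Ahlfors regular of some dimension $Q>0$, it is equivariantly quasisymmetric to $\partial\Gamma$, and $\Gamma$ acts on it by M\"obius maps \cite{Bou95}. This gives the inequality. It also shows that $\Gamma\acts\Tri(Z)$ is properly discontinuous and cocompact. If $\Gamma$ acts cocompactly on a copy of a rank-one symmetric space $S$, then $Z=\partial S$, and equality holds by Pansu's computation of the conformal dimension of $\partial S$ \cite{Pan}.

Conversely, assume that $Q=\cdim_{\AR}(\partial\Gamma)$. The case $Q\le1$ is handled as in \cite[Remark 3.4]{DK}. If $Z$ had topological dimension $0$, then $\Gamma$ would be virtually free and its boundary would have conformal dimension $0$. So the topological and Hausdorff dimensions of $Z$ both equal $1$. In that situation, \cite[Theorem 1.1]{BKqf} provides an invariant copy of $\Hy^2_\R$ on which $\Gamma$ acts cocompactly.

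If $Q>1$, then Theorem \ref{mobthm} gives a M\"obius homeomorphism $\partial S\to\Lambda(\Gamma)$. By Theorem \ref{extension}, it is the boundary map of an isometric embedding $S\to X$. The image is the union of the geodesics with both endpoints in $\Lambda(\Gamma)$. Hence it is $\Gamma$-invariant, and its quotient is compact because the action is convex-cocompact.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{modcor}}]
By \cite[Theorem 3.3]{DK}, each of the three hypotheses implies that $\Hdim(\Lambda(\Gamma))=\cdim_{\AR}(\partial\Gamma)$. Now apply Theorem \ref{mainthm}.
\end{proof}

\end{document}
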